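\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{abcthm}{Theorem}
\renewcommand{\theabcthm}{\Alph{abcthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Hy{\mathbb H}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\eps{\varepsilon}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\Conf{Conf}
\DeclareMathOperator\emb{Emb}
\DeclareMathOperator\Fix{Fix}
\DeclareMathOperator\lk{lk}
\DeclareMathOperator\SO{SO}
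\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Or{O}

\title{The diffeomorphism group of a spherical 3-orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S05, 57R18, 57M60, 58D10}

\begin{document}
\begin{abstract}
We prove the generalised Smale conjecture for spherical 3-orbifolds: for every finite $G\leq\Or(4)$, the inclusion of the isometry group of $S^3/G$ into its diffeomorphism group is a homotopy equivalence. The main geometric step shows that the projective planes isotopic to a level of $\R P^2\times\R$ form a contractible space. We also treat compact groups of positive dimension, and deduce that $\Diff(S^3)$ has an $\Or(4)\times\Or(4)$-equivariant deformation retraction onto $\Or(4)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite subgroup of $\Or(4)$. The quotient $\cO=S^3/G$ is a \emph{spherical 3-orbifold}; the action need not be free, and need not preserve orientation. The symmetries of $\cO$ lift to $S^3$, where they normalise $G$, so that
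\[
\Diff(\cO)=N_{\Diff(S^3)}(G)/G,\qquad \Isom(\cO)=N_{\Or(4)}(G)/G.
\]
The generalised Smale conjecture for spherical 3-orbifolds predicts that these two groups have the same homotopy type (see \cite{MS}). We prove it in all cases.

\begin{abcthm}\label{A}
For every spherical 3-orbifold $\cO$, the inclusion $\Isom(\cO)\hookrightarrow\Diff(\cO)$ is a homotopy equivalence.
\end{abcthm}

Our strategy is to make diffeomorphisms isometric near the singular set, and then to study the complement. The theorem of Hatcher and Ivanov on Haken manifolds applies to this complement unless $\cO$ has an isolated singular point. Such a point is surrounded by two-sided projective planes, which that theorem excludes. The following intermediate result fills the gap. Write $\cP$ for the space of smooth submanifolds of $\R P^2\times\R$ that are isotopic to $\R P^2\times\{0\}$.

\begin{abcthm}\label{B}
The space $\cP$ is contractible.
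\end{abcthm}

The last section extends Theorem~\ref{A} to all closed subgroups of $\Or(4)$. This gives a form of the Smale conjecture that respects every symmetry of the round sphere at once.

\begin{abcthm}\label{C}
There is a strong deformation retraction of $\Diff(S^3)$ onto $\Or(4)$ which commutes with both left and right multiplication by $\Or(4)$.
\end{abcthm}

For trivial $G$, Theorem~\ref{A} is the Smale conjecture, proved by Hatcher \cite{Hat83}. For free actions, many cases are due to Ivanov and to Hong, Kalliongis, McCullough and Rubinstein (see \cite{HKMR}). Bamler and Kleiner completed the free case using Ricci flow \cite{BK23,BK19}, and Ketover and Liokumovich gave a min-max proof for $\R P^3$ and lens spaces \cite{KL}.

For actions that are not free, the strongest general result we know of is due to Mecchia and Seppi \cite{MS}, following Cuccagna and Zimmermann \cite{CZ}. They show that the inclusion in Theorem~\ref{A} is a bijection on $\pi_0$ when $\cO$ is orientable. Their theorem and the free case are both inputs to our proof. We add all higher homotopy groups in the orientable case, and the whole statement, including $\pi_0$, in the non-orientable case.

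The method comes from the work of Boyd and Bregman on Hopf links \cite{BB}, which in turn builds on \cite{Hat76}. The Hopf link is the singular set of $S^3/(\Z/p\times\Z/q)$, and their comparison of smooth and great Hopf links is the counterpart of Theorem~\ref{A} for that orbifold. They slice a family of links by nested ellipsoids and, locally in the parameter, remove intersections until a single transverse crossing with a spanning disc is left. The local constructions can be patched because the choices involved form contractible spaces. We apply this scheme to centrally symmetric spheres in $\R^3$, sliced by concentric round spheres. What is new is the source of the single crossing: any two non-contractible curves in $\R P^2$ meet.

\subsection*{Organisation}
Section~\ref{sec:prelim} fixes notation, states the results we quote, and proves a lemma on spaces of discs. Theorem~\ref{B} is the subject of Section~\ref{sec:planes}, and Theorem~\ref{A} of Section~\ref{sec:finite}. Section~\ref{sec:compact} deals with groups of positive dimension and ends with Theorem~\ref{C}.

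\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Conventions}
Maps are smooth, and spaces of maps or submanifolds carry the $C^\infty$ topology. Surfaces in 3-manifolds are compact, unparametrised and neatly embedded. The group $\Diff_\partial(W)$ consists of the diffeomorphisms that agree with the identity to infinite order along $\partial W$. A subscript $0$ denotes an identity component, and a group or involution as a superscript denotes fixed points. Groups act on maps by conjugation, so $\Diff(W)^G$ is the group of equivariant diffeomorphisms.

In proofs, \emph{equivalence} and \emph{contractible} are meant in the weak sense. This is enough, as the spaces in Theorems~\ref{A} and~\ref{B} are metrisable Fr\'echet manifolds \cite{Palais}. We use two standard facts freely \cite{Cerf}. Restriction of embeddings to a compact submanifold is a fibration, and a tubular neighbourhood is determined up to contractible choice by its derivative along the zero section. Both hold equivariantly, by working with an invariant metric. Accordingly we suppress collars and corners.

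\subsection{Round metrics}
For a closed subgroup $G\leq\Or(4)$, let $\cD(G)=\Diff(S^3)^G$ and $Z(G)=\Or(4)^G$ be its two centralisers. Let $\cR=\Diff(S^3)/\Or(4)$. This is the space of curvature $1$ metrics on $S^3$, and $G$ acts on it by left multiplication.

\begin{lem}\label{lem:rigid}
If $f\in\Diff(S^3)$ and $f^{-1}Gf\leq\Or(4)$, then $f\in\cD(G)\cdot\Or(4)$.
\end{lem}
\begin{proof}
Let $g\in G$ have finite order. Then $g$ and $f^{-1}gf$ have the same trace. If $\det g=-1$, this follows by differentiating at a fixed point. If $\det g=1$, it is de Rham's theorem that smoothly conjugate rotations of a sphere are linearly conjugate \cite{dR}. Elements of finite order are dense in $G$, so the two representations of $G$ have equal characters and are conjugate in $\Or(4)$.
\end{proof}

It follows that $\cR^G=\cD(G)/Z(G)$, and that for finite $G$ this space is also $\Diff(\cO)/\Isom(\cO)$. Theorem~\ref{A} therefore says that $\cR^G$ is contractible, or again that $Z(G)\hookrightarrow\cD(G)$ is an equivalence. In these terms, the earlier results we need are as follows.

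\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}[(a)]
\item If a finite group $G\leq\SO(4)$ acts freely on $S^3$, then $\cR^G$ is contractible \cite{Hat83,HKMR,BK23,BK19,KL}.
\item For every finite $G\leq\SO(4)$, the space $\cR^G$ is path-connected \cite{MS}.
\item Every smooth action of a finite group on $S^3$ is smoothly conjugate to an orthogonal action \cite{DL}.
\end{enumerate}
\end{thm}

\subsection{Aspherical manifolds with boundary}
A 3-manifold is \emph{irreducible} if every embedded sphere bounds a ball, and \emph{$P^2$-irreducible} if in addition it contains no two-sided projective plane. The next theorem is in \cite{Epstein,Gramain} for surfaces. For 3-manifolds it is due to Hatcher \cite{Hat76} and Ivanov \cite{Ivanov}, together with the Smale conjecture \cite{Hat83}.

\begin{thm}\label{thm:HI}
Let $W$ be a compact connected surface or $P^2$-irreducible 3-manifold, with $\partial W\neq\emptyset$. The elements of $\Diff_\partial(W)$ that are homotopic to the identity rel $\partial W$ form a contractible space.
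\end{thm}

Such a $W$ has contractible universal cover $\widetilde W$, and so for $f\in\Diff_\partial(W)$,
\begin{equation}\label{eq:lift}
f\in\Diff_\partial(W)_0\iff\text{some lift of $f$ fixes $\partial\widetilde W$ pointwise.}
\end{equation}
Indeed, a lift of this kind commutes with the deck group, so it is equivariantly homotopic to the identity rel $\partial\widetilde W$.

We also use that $\Diff(S^2)\simeq\Or(3)$, that $\Diff(\R P^2)\simeq\SO(3)$, and that the essential circles in an open annulus form a contractible space \cite{Gramain}.

\begin{lem}\label{lem:product}
Let $\Sigma$ be a compact connected surface with $\partial\Sigma\neq\emptyset$. The surfaces in $\Sigma\times(0,1)$ isotopic to $\Sigma\times\{\frac12\}$ form a contractible space.
\end{lem}
\begin{proof}
The possible boundaries form a contractible space, so we may fix the boundary. The group $\Diff_\partial(\Sigma\times I)$ then acts transitively. It is contractible by Theorem~\ref{thm:HI} and \eqref{eq:lift}, because $\partial(\widetilde\Sigma\times I)$ is connected. An element preserving $\Sigma\times\{\frac12\}$ acts on it by a map homotopic to the identity rel boundary. The stabiliser therefore fibres over $\Diff_\partial(\Sigma)_0$ with fibre $\Diff_\partial(\Sigma\times I)^2$, and is contractible too.
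\end{proof}

\subsection{Spaces of discs}
For $P^2$-irreducible manifolds the next lemma is contained in \cite{Hat76}. We must allow projective planes, so we give a proof. It uses the familiar surgery argument for complexes of disjoint discs or spheres; compare \cite{McC,BBsplit}.

\begin{lem}\label{lem:discs}
Let $W$ be an irreducible 3-manifold, not necessarily compact or orientable, and let $c_1,\dots,c_m\subset\partial W$ be disjoint circles. The space of systems of disjoint discs with boundaries $c_1,\dots,c_m$ is empty or contractible.
\end{lem}
\begin{proof}
Assume that the space is nonempty. Cutting along a disc preserves irreducibility, so by fibring over the first disc we reduce to $m=1$. Let $C\subset\partial W$ be an open annular neighbourhood of $c_1$. It suffices to treat the space $\cE$ of discs whose boundary is an essential circle in $C$.

A \emph{slab} is an embedded $D^2\times I\subset W$ whose levels belong to $\cE$. By Alexander's theorem and Lemma~\ref{lem:product}, the members of $\cE$ contained in a given slab form a contractible space. Let $\mathsf K$ be the simplicial complex whose simplices are the finite sets of pairwise disjoint members of $\cE$. The discs of a simplex $\sigma$ are ordered along $C$. By irreducibility the first and last cobound a slab $W_\sigma$, which contains the others. For a vertex, let $W_\sigma$ be the disc itself. Induction over skeleta gives a map $\phi\colon|\mathsf K|\to\cE$ sending each $\sigma$ to discs contained in $W_\sigma$.

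We first show that every $f\colon S^k\to\cE$ factors through $\phi$ up to homotopy. Choose a continuous family of collars $W(t)\cong f(t)\times[0,k+2]$, with levels $D(t,s)$. Triangulate $S^k$ with a colouring $j$ of the vertices by $1,\dots,k+1$ that is injective on each simplex, and put $g(v)=D(v,j(v))$. If the triangulation is fine enough, then for $t$ in the star of $v$ the disc $g(v)$ lies in $W(t)$, strictly between the levels $j(v)\pm\frac12$. So $g$ is a simplicial map to $\mathsf K$, and $W_{g(\sigma)}\subset W(t)$ for $t\in\sigma$. Now $f$ and $\phi g$ are sections of a bundle whose fibre over $t$ is the contractible space of discs in $W(t)$. Hence they are homotopic.

It remains to contract $g$. Choose $E\in\cE$ transverse to every $g(v)$, with boundary disjoint from theirs. If $E$ misses them all, then $g$ maps into the star of $E$. Otherwise, among all subdiscs of $E$ bounded by circles of intersection, take one, $E'$, that is minimal under inclusion. Say $\partial E'\subset D=g(v)$. The interior of $E'$ misses $D$, and $E'$ misses every $g(w)$ that is disjoint from $D$. Surger $D$ along $E'$, discard the sphere, and push the resulting disc $D'$ off $D$. Then $D'$ is disjoint from $D$ and from all these $g(w)$. Replacing $D$ by $D'$ thus changes $g$ by a homotopy, and it lowers the total number of circles of intersection with $E$. We finish by induction.
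\end{proof}

\begin{lem}\label{lem:irred}
Let $V$ be an irreducible 3-manifold with no closed component, and let $\tau$ be an involution of $V$ with finitely many fixed points. Then $(V\setminus\Fix\tau)/\tau$ is irreducible.
\end{lem}
\begin{proof}
A sphere in the quotient lifts to two disjoint spheres, bounding balls $B$ and $\tau B$. As no component of $V$ is closed, these balls are nested or disjoint. They cannot be nested, since $\tau^2=1$. So $B$ contains no fixed point and embeds in the quotient.
\end{proof}

\section{Flattening projective planes}\label{sec:planes}

The aim of this section is the following statement from the introduction.

\begin{thmB}
The space $\cP$ is contractible.
\end{thmB}

We will cover any compact family in $\cP$ by finitely many open sets, all of whose intersections are contractible.

\subsection{Notation and the critical height}
Write $M=\R P^2\times\R$, with height function $z$ and levels $L_a=z^{-1}(a)$. Since $M\cong(\R^3\setminus0)/\pm1$, it is irreducible by Lemma~\ref{lem:irred}. We call the members of $\cP$ \emph{planes}. A plane $P$ is the image of $L_0$ under a compactly supported diffeomorphism, so its complement has a lower component $P^-$ and an upper component $P^+$. A \emph{pseudoline} is a non-contractible simple closed curve in a level. Two pseudolines in the same level have odd intersection number.

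\begin{lem}\label{lem:height}
There is a continuous function $h\colon\cP\to\R$ such that $L_a\cap P^-$ contains a pseudoline for every $a<h(P)$, and $L_a\cap P^+$ contains a pseudoline for every $a>h(P)$.
\end{lem}
\begin{proof}
Let $H^\pm(P)$ be the set of heights of pseudolines contained in $P^\pm$. Both sets are nonempty. If $L_a$ is transverse to $P$, the circles of $P\cap L_a$ are two-sided in $L_a$ and so bound discs there. Some pseudoline avoids these discs. By Sard's theorem, $H^-(P)\cup H^+(P)$ is therefore dense.

Let $\lambda^-\subset L_a\cap P^-$ and $\lambda^+\subset L_b\cap P^+$ be pseudolines. We claim that $a<b$. They are disjoint, so $a\neq b$; suppose that $a>b$. For large $R$, the curve $\lambda^-$ can be homotoped into $L_{-R}$ inside $P^-\cap\{z\geq-R\}$. The track of this homotopy misses $\lambda^+$, whereas the vertical annulus from $\lambda^-$ down to $L_{-R}$ has odd intersection number with $\lambda^+$. Their sum thus represents a nonzero class in $H_2(\{z\geq-R\},L_{-R};\Z/2)$. This group vanishes, which proves the claim.

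We can now define $h(P)=\sup H^-(P)=\inf H^+(P)$. A pseudoline on one side of $P$ stays on that side when $P$ is perturbed. So the first formula is lower semicontinuous and the second is upper semicontinuous.

Finally let $a<h(P)$. Choose a nearby parallel copy $P_1\subset P^-$ of $P$, transverse to $L_a$, with $h(P_1)>a$. There is a pseudoline in $L_a\setminus P_1$, and it must lie in $P_1^-\subset P^-$. The case $a>h(P)$ is symmetric.
\end{proof}

Call an arc \emph{monotone} if $z$ has nonzero derivative along it.

\begin{lem}\label{lem:arc}
For every compact set of planes there is $\eps>0$ with the following property. If $P$ is in the set, $(y,-\eps)\in P^-$ and $(y,\eps)\in P^+$, then these two points are joined by a monotone arc which meets $P$ exactly once, transversely.
\end{lem}
\begin{proof}
If not, there are counterexamples with $\eps_n\to0$, $P_n\to P$ and $y_n\to y$. Then $x=(y,0)$ lies on $P$. Near $x$, choose defining functions $w_n\to w$ for $P_n$ and $P$ that are positive on the upper side. If $\partial_zw(x)\neq0$, the vertical segment works for large $n$. Otherwise $dw$ and $dz$ are independent at $x$, and we complete them to local coordinates $(w,z,v)$. For large $n$ the functions $(w_n,z,v)$ are coordinates on a neighbourhood of $x$ of fixed size, and the straight segment in these coordinates works.
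\end{proof}

\subsection{Planes dual to a single graph}

\begin{defn}
A \emph{cage} of height $\eps$ is a graph $\Gamma=\Lambda^-\cup a_1\cup\dots\cup a_m\cup\Lambda^+$ in $M$, with $m\geq1$. Here $\Lambda^\pm$ is a finite union of pairwise transverse pseudolines in $L_{\pm\eps}$, and the $a_i$ are disjoint monotone arcs from $\Lambda^-$ to $\Lambda^+$. A plane $P$ is \emph{dual} to $\Gamma$ if $\Lambda^\pm\subset P^\pm$ and $P$ meets each $a_i$ exactly once, transversely. We write $\cP(\Gamma)$ for the set of dual planes.
\end{defn}

The set $\cP(\Gamma)$ is open in $\cP$ and contains $L_0$. Each $\Lambda^\pm$ is connected and contains a pseudoline, so it cuts its level into discs.

\begin{lem}\label{lem:cage}
For every cage $\Gamma$, the space $\cP(\Gamma)$ is contractible.
\end{lem}
\begin{proof}
Let $U$ be a regular neighbourhood of $\Gamma$, and let $W$ be the closure of its complement. Since $\Gamma$ is connected and lies in no ball, $W$ is irreducible. By uniqueness of tubular neighbourhoods, we may replace $\cP(\Gamma)$ by the subspace $\cP_U$ of planes that meet $U$ in just one horizontal meridian disc for each $a_i$. For such a plane $P$ put $S=P\cap W$.

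\textbf{Step 1.} \emph{The surface $S$ is incompressible in $W$.}
Let $D\subset W$ be a disc with $D\cap S=\partial D$. Its boundary is contractible in $M$, hence in $P$, and bounds a disc $D'\subset P$. The sphere $D\cup D'$ misses $\Lambda^\pm$, and therefore so does the ball it bounds. Each $a_i$ thus meets this sphere an even number of times. It meets it at most once, so $D'\subset S$.

\textbf{Step 2.} \emph{The inclusion of the subspace $\cP_U'$ of planes lying in $\{|z|<\eps\}$ is an equivalence.}
The intersection $E=W\cap(L_{-\eps}\cup L_\eps)$ is a system of discs. Let $\mathcal T$ be the space of pairs $(P,E')$, where $P\in\cP_U$ and $E'\subset W\setminus S$ is a system of discs with $\partial E'=\partial E$. Both projections from $\mathcal T$ are fibrations, by isotopy extension.

The fibre over $P$ is nonempty, since by Step 1 the circles of $E\cap S$ can be removed by innermost disc exchanges. Moreover $W\setminus S$ is irreducible, because $S$ is connected and reaches $\partial W$. By Lemma~\ref{lem:discs} this fibre is contractible, so $\mathcal T\to\cP_U$ is an equivalence. By the same lemma the other projection has contractible base, and its fibre over $E$ is $\cP'_U$. So $\cP_U'\to\mathcal T$ is an equivalence as well.

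\textbf{Step 3.} \emph{The space $\cP_U'$ is contractible.}
Straightening the arcs $a_i$ identifies $W\cap\{|z|\leq\eps\}$ with $\Sigma\times I$, where $\Sigma$ is $\R P^2$ with $m$ open discs removed. For $P\in\cP'_U$, the surface $S$ divides $\Sigma\times I$ into pieces $W^-$ and $W^+$, containing the bottom and the top. By Step 1 and the loop theorem, $\pi_1\Sigma$ is the amalgamated product of $\pi_1W^-$ and $\pi_1W^+$ over $\pi_1S$. Each factor is the whole group, so their intersection $\pi_1S$ is too. An irreducible compact 3-manifold whose fundamental group is infinite and is carried isomorphically by a boundary subsurface is a product over that subsurface \cite[Chapter~10]{Hempel}. Hence $W^-$ is a product and $S$ is isotopic to a level. Conversely, every surface isotopic to a level caps off to a dual plane. Now apply Lemma~\ref{lem:product}.
\end{proof}

\subsection{Passing to families}

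\begin{proof}[Proof of Theorem~\ref{B}]
Let $P_t$, $t\in S^k$, be a family of planes. After translating $P_t$ vertically by $-h(P_t)$, which changes the family by a homotopy, we have $h(P_t)=0$ for all $t$. Take $\eps$ from Lemma~\ref{lem:arc}.

Fix $t$. Lemma~\ref{lem:height} gives pseudolines $\lambda^\pm\subset L_{\pm\eps}\cap P_t^\pm$. Their projections to $\R P^2$ share a point $y$, and Lemma~\ref{lem:arc} joins $(y,-\eps)$ to $(y,\eps)$ by an arc $a$. Then $P_t$ is dual to the cage $\lambda^-\cup a\cup\lambda^+$.

Duality is an open condition on the plane and on the cage. We can therefore cover $S^k$ by compact sets $T_1,\dots,T_n$, and find cages $\Gamma_i$ of height $\eps$, such that $P_t\in\cP(\Gamma_i)$ for $t\in T_i$. After small level-preserving perturbations, the arcs of different cages are disjoint and their pseudolines are transverse. Every nonempty union of the $\Gamma_i$ is then a cage, and
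\[
\bigcap_{i\in\sigma}\cP(\Gamma_i)=\cP\Big(\bigcup_{i\in\sigma}\Gamma_i\Big)
\]
is contractible by Lemma~\ref{lem:cage}. By the nerve lemma, $\bigcup_i\cP(\Gamma_i)$ is equivalent to a simplex. It contains the family, which is therefore null-homotopic.
\end{proof}

\subsection{Involutions with isolated fixed points}
We will use Theorem~\ref{B} in the following form.

\begin{lem}\label{lem:handlebody}
Let $V$ be a finite disjoint union of orientable handlebodies, and let $\tau$ be an involution of $V$ with finitely many fixed points. Then $\Diff_\partial(V)^\tau$ is contractible.
\end{lem}
\begin{proof}
First let $V=D^3$ and $\tau=-1$. Taking the image of the boundary makes $\emb(D^3,\R^3)^\tau$ a principal $\Diff(D^3)^\tau$-bundle over $\cP$. Linearising at the origin shows that its total space is equivalent to $\Or(3)$. By Theorem~\ref{B}, the inclusion $\Or(3)\to\Diff(D^3)^\tau$ is an equivalence. So is $\Or(3)\to\Diff(S^2)^\tau$, and hence $\Diff_\partial(D^3)^\tau$ is contractible.

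Next let $V$ be a union of balls. A pair of balls exchanged by $\tau$ contributes the contractible factor $\Diff_\partial(D^3)$. On an invariant ball $\tau$ is conjugate to $-1$, by Theorem~\ref{thm:known}(c) applied to the action of $\Z/2\times\Z/2$ on the double.

In general we induct on the sum of the squares of the genera. Put $W=(V\setminus\Fix\tau)/\tau$. If some component of $V$ has positive genus, then $\partial W$ is not $\pi_1$-injective, and the loop theorem gives a disc $E\subset W$ with essential boundary. The embeddings of $E$ in $W$ rel $\partial E$ form a contractible space, by Lemmas~\ref{lem:irred} and~\ref{lem:discs} and the contractibility of $\Diff_\partial(D^2)$. So cutting $V$ along the two lifts of $E$ does not change the homotopy type of $\Diff_\partial(V)^\tau$, and it lowers the sum.
\end{proof}

\section{Comparing isometries and diffeomorphisms}\label{sec:finite}

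Throughout this section $G\leq\Or(4)$ is finite. Put $G^+=G\cap\SO(4)$ and $Z^+=Z(G^+)$. If $G\neq G^+$, fix $\tau\in G\setminus G^+$. It acts as an involution on $\cD(G^+)$ and $Z^+$, with fixed subgroups $\cD(G)$ and $Z(G)$.

A nontrivial element of $G^+$ with a fixed point fixes exactly a great circle. We call it a \emph{rotation} and the circle its \emph{axis}. Let $F$ be the union of the axes. We first dispose of the groups that have none.

\begin{lem}\label{lem:noaxes}
If $F=\emptyset$, then $Z(G)\hookrightarrow\cD(G)$ is an equivalence.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:known}(a) we may assume $G\neq G^+$. Every $g\in G\setminus G^+$ has a fixed point, so $g^2=1$ and $\pm g$ is a reflection. Up to sign, each element of $G^+$ is then a product of two reflections. Its square has a fixed point, and so is trivial. As $G^+$ acts freely, $G^+\leq\{\pm1\}$. Thus $G$ is $\langle r\rangle$, $\langle r,-1\rangle$ or $\langle -r\rangle$ for a reflection $r$, and $Z(G)=\Or(3)\times\Or(1)$.

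In the first two cases, restrict diffeomorphisms to a tubular neighbourhood of the mirror of $r$. In the third, restrict to a hemisphere centred at a fixed point. In each case $Z(G)$ maps by an equivalence to the resulting space of equivariant embeddings. The fibre is $\Diff_\partial(D^3)$ or $\Diff_\partial(D^3)^{\pm1}$, and these are contractible by Theorem~\ref{thm:HI} and Lemma~\ref{lem:handlebody}.
\end{proof}

\subsection{Rounding near the axes}
From now on $F\neq\emptyset$. A \emph{vertex} is a point on two or more axes. Let $N$ be the union of the balls of a small radius about the vertices and the tubes of a much smaller radius about the axes. Let $X$ be the closure of $S^3\setminus N$. Two great circles either meet or link, so no sphere separates $F$ and $X$ is irreducible. The group $G^+$ acts freely on $X$. Hence $Y=X/G^+$ is a compact, connected, orientable, irreducible 3-manifold with nonempty boundary, and Theorem~\ref{thm:HI} applies to it.

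Let $A$ be the compact Lie group of isometries of $N$ that commute with $G^+$. The group $A_0$ acts trivially on each component of $N$ containing a vertex. Any other component is a tube about an axis $C$, and there $A_0$ acts through the maximal torus $T_C\leq\SO(4)$ preserving $C$. So $A_0$ is a torus. Restriction embeds $Z^+$ in $A$, so $Z_0^+$ is also a torus. Define
\[
\cB=\{f\in\cD(G^+)\mid f|_N\in A\}.
\]

\begin{lem}\label{lem:round}
The inclusion $\cB\hookrightarrow\cD(G^+)$ is an equivalence. If $G\neq G^+$, so is $\cB^\tau\hookrightarrow\cD(G)$.
\end{lem}
\begin{proof}
Let $\cN$ be the union of the path components of $\emb(N,S^3)^{G^+}$ that meet $A$. By Theorem~\ref{thm:known}(b), every component of $\cD(G^+)$ contains an isometry. Restriction thus gives fibrations $\cD(G^+)\to\cN$ and $\cD(G)\to\cN^\tau$. The preimages of $A$ and $A^\tau$ are $\cB$ and $\cB^\tau$, so we must show that $A\to\cN$ and $A^\tau\to\cN^\tau$ are equivalences.

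An equivariant embedding preserves stabilisers, so it restricts to a homeomorphism of $F$ permuting the vertices. We simplify it in three stages, each valid for $G^+$ and for $G$.
\begin{itemize}
\item By differentiation and polar decomposition, the space of equivariant embeddings of the vertex balls is equivalent to its subspace of isometric embeddings. This subspace is finite, since two rotations of $\R^3$ with different axes have finite common centraliser in $\Or(3)$. We may therefore restrict to embeddings that are isometric on these balls.
\item The rest of $N$ is a disc bundle over a compact 1-manifold in $F$. By the tubular neighbourhood theorem and polar decomposition, we may replace its embeddings by orthogonal maps of the normal bundle, prescribed at the ends. In suitable arc-length parameters and parallel frames on a component and its image, such a map is $(s,w)\mapsto(\varphi(s),e^{i\theta(s)}w)$.
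\item Over an arc, the pairs $(\varphi,\theta)$ in the path component of an isometry form a convex set containing no other isometry, and we contract linearly to that isometry. Over a circle, these pairs have the form $(s+a+u(s),\,b+v(s))$, with $u$ and $v$ periodic of mean zero, and we scale $u$ and $v$ to zero.
\end{itemize}
The homotopies in the last stage do not depend on the parameters and frames chosen. They therefore commute with $G$, and they retract onto $A$.
\end{proof}

Let $\cK=\Diff_\partial(X)^{G^+}$ be the kernel of $\cB\to A$. Lifting isotopies identifies $\cK_0$ with $\Diff_\partial(Y)_0$, which is contractible. The Lie algebra of $A$ consists of vector fields on $N$. Extending these to $S^3$, linearly and $G$-equivariantly, gives a local section of $\cB\to A$ that commutes with $\tau$. Consequently
\[
Q=\cB/\cK_0
\]
is a Lie group covering an open subgroup of $A$, and $\cB\to Q$ is an equivalence. Note that $Q_0$ is abelian and that $Z^+$ embeds in $Q$.

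\subsection{Loops of diffeomorphisms}

\begin{lem}\label{lem:loops}
The map $\pi_1(Z^+)\to\pi_1(\cB)$ is an isomorphism.
\end{lem}
\begin{proof}
Both groups inject into $\pi_1(A)$, the first because $Z_0^+$ is a subtorus of $A_0$, and the second because $\cK_0$ is contractible. A loop $c$ in $\cB$ can be homotoped so that $c|_N$ is a homomorphism $S^1\to A_0$. We must show that this homomorphism has image in $Z^+$. We may assume that it is nontrivial on the tube about some vertex-free axis $C_1$.

Let $\gamma\in H_1(X)$ be the class of the loop $\theta\mapsto c_\theta(x)$, which is independent of $x\in X$. Orient the axes. Suppose that $c$ turns the tube about a vertex-free axis $C_i$ a total of $a_i$ times along $C_i$ and $b_i$ times around it. Taking $x$ on the boundary of this tube gives
\begin{equation}\label{eq:link}
\lk(\gamma,C_i)=b_i,\qquad \lk(\gamma,C)=a_i\lk(C_i,C)=\pm a_i
\end{equation}
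for every other axis $C$. If $F\neq C_1$, it follows that $\gamma\neq0$. There is then no vertex, since $c$ is constant on the vertex balls. So $F$ is a disjoint union of great circles $C_1,\dots,C_m$.

Suppose $m\leq2$. If $m=2$, a rotation about $C_1$ preserves $C_2$, which forces $C_2=C_1^\perp$. The circle in $T_{C_1}$ that agrees with $c$ near $C_1$ thus preserves $N$, and by \eqref{eq:link} it agrees with $c$ on all of $N$. It commutes with $G^+$ on $N$, hence everywhere, as required.

Suppose $m\geq3$. By \eqref{eq:link}, $b_j=a_i\lk(C_i,C_j)$ for all $i\neq j$, so all the numbers $|a_i|$ and $|b_j|$ have a common value $a>0$. Reorient the axes so that every $a_i$ equals $a$. These orientations are $G^+$-invariant, because $c$ commutes with $G^+$. Also $\lk(C_i,C_j)=b_i/a=b_j/a$, so all the linking numbers are equal.

Let $\omega_i\in\Lambda^2\R^4$ be the unit bivector of the oriented plane of $C_i$. Then $\omega_i\wedge\omega_i=0$, while $\omega_i\wedge\omega_j$ has the sign of $\lk(C_i,C_j)$. So $\omega=\sum\omega_i$ satisfies $\omega\wedge\omega\neq0$. In other words, $\omega$ is an invertible skew matrix commuting with $G^+$. Its orthogonal polar factor is a complex structure $J$, and the circle $e^{\theta J}$ lies in $Z^+$ and runs once along $C_1$. Multiplying $c$ by a power of this loop makes $a_1$ zero. All $a_i$ and $b_j$ then vanish, so $c|_N$ is itself a power of $e^{\theta J}$.
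\end{proof}

\begin{lem}\label{lem:vector}
The space $Q/Z^+$ equals $Q_0/Z_0^+$, and this is a real vector space.
\end{lem}
\begin{proof}
The connected abelian Lie group $Q_0/Z_0^+$ is simply connected by Lemma~\ref{lem:loops}, so it is a vector space. It has no nontrivial compact subgroup, so $Z^+\cap Q_0=Z_0^+$. Finally $Q=Q_0Z^+$, by Theorem~\ref{thm:known}(b) and Lemma~\ref{lem:round}.
\end{proof}

\subsection{Reversing orientation}
Assume in this subsection that $G\neq G^+$. Then $\tau$ induces an orientation-reversing involution of $Y$. A nontrivial stabiliser in $G$ of a point of $X$ has order two, and is generated by $r$ or $-r$ for a reflection $r$. The fixed set of $\tau$ in $Y$ therefore consists of a surface $\Phi$ and finitely many isolated points. Every great 2-sphere meets $F$, so every component of $\Phi$ has nonempty boundary.

\begin{lem}\label{lem:isolated}
If $\tau$ has an isolated fixed point in $Y$, then $\pi_1(Y)$ is free.
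\end{lem}
\begin{proof}
We show that the axes have a common point. Then $S^3\setminus F$ is the product of a punctured sphere with $\R$. So $\pi_1(Y)$ is torsion-free and virtually free, hence free \cite{Stallings}.

Let $p\in X$ have stabiliser $\{1,-r\}$, where $r$ is the reflection in $p^\perp$. The set $\Delta=\pm G\cdot p$ is preserved by the reflections in its elements, so it is a root system in the sense of \cite{Humphreys}. Products of an even number of these reflections lie in $G^+$. No root lies on an axis, so $G^+$ acts freely on $\Delta$, and no root is orthogonal to two non-parallel roots.

The group $\pm G$ is transitive on $\Delta$, so the irreducible components of $\Delta$ all have the same type. In ranks $3$ and $4$ the candidates are
\[
A_1^3,\ A_3,\ B_3,\ H_3,\qquad A_1^4,\ I_2(m)^2,\ A_4,\ B_4,\ D_4,\ F_4,\ H_4.
\]
All except $A_3$ have a root orthogonal to two non-parallel roots. Three cases remain. Let $V$ be the span of $\Delta$. The fixed plane of any rotation splits along $V\oplus V^\perp$.
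\begin{itemize}
\item If $\Delta=A_1$, then $|G^+|=2$ and there is only one axis.
\item Let $\Delta=A_3$, which up to scale is $\{\pm e_i\pm e_j\}\subset\R^3$. A rotation whose fixed plane does not contain the line $V^\perp$ acts on $V$ as a reflection preserving $\Delta$. Its mirror is $x_i=0$ or $x_i=\pm x_j$, and so contains a root. This is impossible, so every axis meets $V^\perp$.
\item Let $\Delta=I_2(m)$ with $m\geq2$, a regular $2m$-gon. Then $G^+$ acts faithfully on $V$. A rotation whose fixed plane is not $V^\perp$ acts as a reflection on both $V$ and $V^\perp$. Its mirror in $V$ contains no root, so it bisects a side of the polygon. Two such rotations therefore differ on $V$, and hence on $\R^4$, by a product of two root reflections. This product is trivial on $V^\perp$, so the two rotations fix the same line in $V^\perp$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lem:exterior}
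The group $\cK_0^\tau=\Diff_\partial(Y)_0\cap\Diff(Y)^\tau$ is contractible.
\end{lem}
\begin{proof}
Let $\widetilde\Phi$ be a component of the preimage of $\Phi$ in the contractible manifold $\widetilde Y$. It is a component of the fixed set of an involution lifting $\tau$, so it is $\Z/2$-acyclic by Smith theory \cite{Bredon}. As it is a surface with boundary, it is simply connected.

Each $f\in\cK_0^\tau$ has a lift $\tilde f$ fixing $\partial\widetilde Y$ pointwise. This lift preserves $\widetilde\Phi$ and fixes its boundary, so $f|_\Phi\in\Diff_\partial(\Phi)_0$ by \eqref{eq:lift}. The latter group is contractible. Hence $\cK_0^\tau$ is equivalent to its subgroup $\mathcal H$ of elements that are the identity on an invariant tubular neighbourhood of $\Phi$.

Let $Y'$ be the closure of the complement of this neighbourhood. Its components are irreducible, since each component of $\Phi$ reaches $\partial Y$. They are $\pi_1$-injective in $Y$, since the components of $\Phi$ are.

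Suppose that $\tau$ has an isolated fixed point. By Lemma~\ref{lem:isolated}, the components of $Y'$ have free fundamental groups, so they are handlebodies. By Lemma~\ref{lem:handlebody}, $\Diff_\partial(Y')^\tau$ is contractible. In particular it is connected, and so it equals $\mathcal H$.

Otherwise $\tau$ acts freely on $Y'$. The components of $W=Y'/\tau$ are irreducible by Lemma~\ref{lem:irred} and are aspherical, so they are $P^2$-irreducible. Their universal covers are components of the preimage of $Y'$ in $\widetilde Y$. For $f\in\mathcal H$, the lift $\tilde f$ is the identity on $\partial\widetilde Y$ and on the tubular neighbourhood of every $\widetilde\Phi$, so it fixes the boundaries of these covers. By \eqref{eq:lift}, $f$ descends to an element of $\Diff_\partial(W)_0$. Conversely, every element of that group lifts uniquely to $\mathcal H$. So $\mathcal H\cong\Diff_\partial(W)_0$, which is contractible by Theorem~\ref{thm:HI}.
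\end{proof}

\begin{thmA}
For every spherical 3-orbifold $\cO$, the inclusion $\Isom(\cO)\hookrightarrow\Diff(\cO)$ is a homotopy equivalence.
\end{thmA}
\begin{proof}
We must show that $Z(G)\hookrightarrow\cD(G)$ is an equivalence. By Lemma~\ref{lem:noaxes} we may assume $F\neq\emptyset$. If $G=G^+$, then $Z^+\to Q$ is an equivalence by Lemma~\ref{lem:vector}. So are $\cB\to Q$ and $\cB\to\cD(G)$, and the result follows.

Suppose $G\neq G^+$. The involution $\tau$ acts linearly on the vector space $\mathbb V=Q/Z^+$, and $Q^\tau/Z(G)$ injects into $\mathbb V^\tau$. By averaging, the Lie algebra of $Q^\tau$ maps onto $\mathbb V^\tau$. So $Q^\tau/Z(G)=\mathbb V^\tau$, and $Z(G)\to Q^\tau$ is an equivalence.

The homomorphism $\cB^\tau\to Q^\tau$ has a local section, so its image is open. The image contains $Z(G)$, so it is all of $Q^\tau$. The kernel is $\cK_0^\tau$, which is contractible by Lemma~\ref{lem:exterior}. It follows that $Z(G)\to\cB^\tau$ is an equivalence, and Lemma~\ref{lem:round} completes the proof.
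\end{proof}

\begin{rem}
Dinkelbach and Leeb \cite{DL} show that any smooth action of a finite group on a spherical 3-manifold preserves a metric of curvature $1$. Lifting to $S^3$ and applying Theorem~\ref{A} shows that the space of all such metrics is contractible.
\end{rem}

\section{Groups of positive dimension}\label{sec:compact}

For groups of positive dimension the orbit space has dimension at most two, and uniformisation takes the place of 3-manifold topology. We pass to fixed sets by the following averaging argument.

\begin{lem}\label{lem:average}
Let a finite group $\pi$ act on a fibre bundle $E\to E'$ with metrisable base. Suppose that the fibres are affine Fr\'echet spaces or hyperbolic spaces, and that $\pi$ and the structure group preserve this structure. Then $E^\pi\to(E')^\pi$ is a homotopy equivalence.
\end{lem}
\begin{proof}
Choose a section over $(E')^\pi$ and replace it by the barycentre of its translates under $\pi$. Then contract each fibre to this section along geodesics.
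\end{proof}

\begin{thm}\label{thm:compact}
For every closed subgroup $G\leq\Or(4)$, the inclusion $Z(G)\hookrightarrow\cD(G)$ is a homotopy equivalence.
\end{thm}
\begin{proof}
Let $H=G_0$ and $\pi=G/H$. We must show that $\cR^G=(\cR^H)^\pi$ is contractible, where $\pi$ acts on $\cR^H=\cD(H)/Z(H)$ by conjugation. Theorem~\ref{A} covers trivial $H$. Otherwise, up to conjugacy, $H$ contains $\SU(2)$ or is one of $\SO(3)$, a maximal torus $T^2$, or a circle.

If $H$ contains $\SU(2)$, an equivariant diffeomorphism is a translation of the group $S^3$. So $\cR^H$ is a point.

If $H$ is $\SO(3)$ or $T^2$, the orbit space is an interval, with arc-length coordinate $s$. Let $x$ be the coordinate on the orbits. Modulo $Z(H)$, the equivariant diffeomorphisms are
\[
(s,x)\mapsto(\varphi(s),x)\qquad\text{and}\qquad(s,x)\mapsto(\varphi(s),x+u(s))
\]
respectively. Here $\varphi$ is an increasing diffeomorphism that extends to a smooth odd function about each endpoint. The function $u$ is $\R^2$-valued, extends to a smooth even function about each endpoint, and is taken modulo constants. So $\cR^H$ is a convex set on which $\pi$ acts affinely, and the fixed set is nonempty and convex.

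Finally let $H$ be a circle, acting on $\C^2$ with coprime weights $p\geq q\geq0$. The orbifold $B=S^3/H$ is a sphere with at most two cone points, of distinct orders, if $q>0$. It is a disc with mirror boundary if $q=0$. Each $f\in\cD(H)$ induces a diffeomorphism of $B$. This is clear in slices when $q>0$. Near a fixed circle it holds because, by Whitney's theorem on even functions,
\[
f(t,w)=\big(T(t,|w|^2),\,U(t,|w|^2)\,w\big)
\]
with $T,U$ smooth and $U\neq0$. The same local descriptions show that vector fields on $B$ lift horizontally to smooth invariant fields. They also show that the kernel $\mathcal G$ of $\cD(H)\to\Diff(B)$ consists of the maps $x\mapsto e^{iv(x)}\cdot x$, with $v$ a smooth invariant real function.

If $q>0$, then $f$ preserves the nonzero linking number of two oriented orbits, so it preserves the orientations of $S^3$ and $B$. If $q=0$, some element of $Z(H)$ reverses the orientation of $B$. In both cases $\cR^H=\cD'/Z'$, where the primes denote the subgroups of $\cD(H)$ and $Z(H)$ preserving the orientation of $B$.

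Let $\Conf^+(B)$ be the group of orientation-preserving conformal automorphisms of $B$. We apply uniformisation with parameters \cite{AB,EE} to the underlying sphere, or to the double of the disc, with elliptic regularity in orbifold charts. This makes $\Diff^+(B)$ a principal $\Conf^+(B)$-bundle over the convex space $\mathcal C$ of smooth Beltrami coefficients on $B$, on which $\pi$ acts linearly. For a sphere with $0$, $1$ or $2$ cone points, and for the disc, $\Conf^+(B)$ is respectively
\[
\mathrm{PSL}_2(\C),\qquad \C\rtimes\C^*,\qquad \C^*,\qquad \mathrm{PSL}_2(\R).
\]
In each case $\overline Z=Z'/H$ is a maximal compact subgroup, and the quotients are $\Hy^3$, $\Hy^3$, $\R$ and $\Hy^2$. In particular $\Diff^+(B)$ is connected. Lifting isotopies then shows that $\cD'\to\Diff^+(B)$ is onto and has local sections.

We obtain $\pi$-equivariant fibre bundles
\[
\cR^H=\cD'/Z'\longrightarrow\Diff^+(B)/\overline Z\longrightarrow\mathcal C.
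\]
The first is a principal bundle for the vector space $\mathcal G/H$ of invariant functions modulo constants. The second has hyperbolic spaces or lines as fibres. By Lemma~\ref{lem:average}, $(\cR^H)^\pi$ is equivalent to the convex set $\mathcal C^\pi$.
\end{proof}

\begin{thmC}
There is a strong deformation retraction of $\Diff(S^3)$ onto $\Or(4)$ which commutes with both left and right multiplication by $\Or(4)$.
\end{thmC}
\begin{proof}
Let $K=\Or(4)\times\Or(4)$ act by $(a,b)\cdot f=afb^{-1}$. The Fr\'echet space $C^\infty(S^3,\R^4)$ is a $K$-equivariant absolute retract, by Dugundji's extension theorem and averaging. The map $f\mapsto f/|f|$ retracts an invariant open subset of it onto $\Diff(S^3)$. So $\Diff(S^3)$ is a $K$-ANR, as is the compact manifold $\Or(4)$.

Let $L\leq K$ be a closed subgroup fixing some $f\in\Diff(S^3)$, and let $G$ be its projection to the first factor. Then $L=\{(a,f^{-1}af)\mid a\in G\}$. By Lemma~\ref{lem:rigid}, $L$ also fixes some $u\in\Or(4)$. The inclusion of fixed sets is therefore $Z(G)u\hookrightarrow\cD(G)u$, which is a homotopy equivalence by Theorem~\ref{thm:compact}. For all other closed subgroups, both fixed sets are empty.

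By a theorem of James and Segal \cite{JS}, a map of $K$-ANRs that is a homotopy equivalence on the fixed set of every closed subgroup is a $K$-homotopy equivalence. A closed inclusion of $K$-ANRs has the equivariant homotopy extension property, so $\Or(4)$ is an equivariant strong deformation retract.
\end{proof}

\end{document}
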